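\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}
\begin{center}
{\large\bf Attractors and repellers near elliptic points\\ of almost every analytic reversible map}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\em We prove that, with probability one, all symmetric elliptic points and all KAM-curves of a real-analytic reversible surface map are accumulated by sinks and sources. Near an elliptic point the number of sinks grows at least as a power of the period. In a finite-parameter family the accumulation holds, almost surely, for every parameter value at which the point is non-degenerate.}\\

Let $M$ be a real-analytic surface with an analytic involution $g$. A diffeomorphism $f$ of $M$ is {\em reversible} if $f^{-1}=g\circ f\circ g$, that is, if $h=f\circ g$ is an involution too. An orbit is {\em symmetric} if $g$ takes it to itself. A symmetric periodic orbit passes through a fixed point of $g$ or of $h$; it is {\em elliptic} if its multipliers are $e^{\pm i\psi}\neq\pm1$. Sinks and sources (hyperbolic attracting and repelling periodic orbits) are never symmetric, and $g$ takes each sink to a source of the same period.

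Gonchenko, Lamb, Rios and Turaev \cite{GLRT}, building on \cite{LS,DGGLS}, showed that for a residual set of reversible maps all symmetric elliptic points are accumulated by sinks, sources and elliptic points. In the smooth case Gonchenko and Turaev \cite{GT} proved further that the dynamics near such points is generically universal. These are Baire category results. They do not say whether a map picked at random has any sinks near its elliptic points, and they give no control of the periods. The distinction matters: by Gorodetski and Kaloshin \cite{GK}, a prevalent dissipative map near a homoclinic tangency has only finitely many sinks of bounded cyclicity.

We show that near reversible elliptic points infinitely many sinks coexist with probability one. The probability is given by a ``Hilbert brick'' of perturbations, as in \cite{KH}. Embed $M$ as a closed analytic submanifold of the cube $(-1,1)^\nu$, and let $\mathrm{pr}$ be an analytic retraction of a neighbourhood of $M$ onto $M$. For a power series $X=\sum X_\alpha x^\alpha$ in $\nu$ variables put
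$$\|X\|_R=\sum |X_\alpha|R^{|\alpha|},$$
where $|X_\alpha|$ is the sum of the moduli of the components. Fix any $R\geq4$. Let $\Omega$ be the probability space of series whose coefficients $X_\alpha$ are independent and uniformly distributed in the cubes $[-R^{-|\alpha|},R^{-|\alpha|}]^\nu$. Fix a positive analytic function $\epsilon$ on $M$, so small in the Whitney $C^1$-topology that
$$\phi_X(x)=\mathrm{pr}\,(x+\epsilon(x)X(x))$$
is a diffeomorphism for all $X\in\Omega$. For compact $M$ any small constant will do. The random perturbation of $f$ is the reversible map
$$f_X=\phi_X\circ h\circ\phi_X^{-1}\circ g .$$
The main result is as follows.\\

\noindent{\bf Theorem 1.} {\em Let $f$ be any real-analytic reversible map. For almost every $X\in\Omega$, each symmetric elliptic periodic point $O$ of $f_X$ is a limit of sinks, of sources and of other symmetric elliptic points. Moreover, every neighbourhood of the orbit of $O$ contains, for all large $n$, at least $n^{1/4}$ sinks and $n^{1/4}$ sources of period at most $n$.}\\

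The measure does not depend on $f$, so this is prevalence in the sense of \cite{HSY}, with conjugation of $h$ in place of translation. An exceptional set is unavoidable, since area-preserving maps have no sinks. However, this set is so thin that families with any finite number of parameters miss it.

To state this, recall the reversible Birkhoff normal form \cite{Sevr}. Let $O$ be an elliptic point of period $m$, fixed by $g$ or $h$, and let $e^{ij\psi}\ne1$ for $1\le j\le n$. Then near $O$ there is a real-analytic complex-valued coordinate $\zeta$ in which the involution is the complex conjugation $\zeta\mapsto\zeta^*$, and $P=f^m$ is
\begin{equation}\label{nf}
\zeta\mapsto\zeta e^{i\Psi(\zeta\zeta^*)}+O(|\zeta|^{n}),\qquad \Psi(t)=\psi+\Psi_1t+\dots,
\end{equation}
with a real polynomial $\Psi$. The coordinate is obtained by linearising the involution and then making a polynomial change determined by the $n$-jet of $P$ at $O$. We call the orbit {\em non-degenerate} if the non-resonance condition holds with $n=4$ and $\Psi_1\ne0$. We call it {\em regular} if, in addition, the condition holds with $n=500$.\\

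\noindent{\bf Theorem 2.} {\em Let $f_a$, $a\in[0,1]^d$, $d\ge0$, be any real-analytic family of reversible maps. For almost every $X\in\Omega$, the conclusions of Theorem 1 hold for {\bf every} $a$ and for each regular symmetric elliptic orbit of $(f_a)_X$.}\\

Theorems 4 and 5 at the end of the paper extend the accumulation by sinks and sources to all non-degenerate elliptic points, to KAM-curves, and to generic $C^r$-families, $3\le r\le\infty$.

Without reversibility, locally generic families with infinitely many sinks at every parameter value were found by Berger \cite{Be} in finite smoothness. Berger and Biebler \cite{BB} obtained almost every parameter value for locally generic $C^\infty$-families of surface endomorphisms, and Mints and Turaev \cite{MT} obtained open sets of parameter values for locally dense families of smooth diffeomorphisms. The analytic case and the case of surface diffeomorphisms are listed as open in \cite{BB}. Theorem 2 treats both, though only within the reversible class.

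We do not unfold homoclinic tangencies. In a resonance zone, an iterate of $P$ is usually close to a small time shift of the pendulum. Theorem 3 below says that such a zone contains many non-symmetric periodic orbits with non-real multipliers, unless the splitting of its separatrices is much smaller than exponential. The latter event is very improbable, and almost surely the orbits found are sinks or sources.

Several ingredients are known from conservative dynamics. Analytic perturbations of resonances near elliptic points go back to Zehnder \cite{Z}, and the prevalence of pendulum-like resonances was studied by Biasco and Chierchia \cite{BC}. Exponential upper bounds on the splitting for maps close to the identity are due to Fontich and Sim\'o \cite{FS}. The separatrix map and its reduction to standard-like maps are described in \cite{Ch,PT}, where elliptic islands near separatrices are also discussed. We prove the reversible versions that we need.\\

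We first fix the setting. Write $z=(a,X)$ and $f_z=(f_a)_X$, and measure distances between parameters, real or complex, in the norm $|a|+\|X\|_2$. Put $N=10d+10$.

Suppose that a symmetric periodic orbit of $f_z$ contains no fixed point of $g$. Then we replace the pair $(f_z,g)$ by $(\phi_X^{-1}\circ f_z^{-1}\circ\phi_X,\,f_a\circ g)$, which exchanges the roles of the two involutions and does not affect our conclusions. So we may always assume that {\em the orbit contains a point $O$ fixed by $g$, and $g$ does not depend on $X$}.

A dot will denote the derivative with respect to $X$ in a direction $Y$. In both cases a change of $X$ conjugates the second involution, so
\begin{equation}\label{var}
\dot f=V\circ f-Df\cdot g_*V,\qquad V(x)=B(x)\,Y(\chi(x)).
\end{equation}
Here $B(x):\mathbb R^\nu\to T_xM$ is surjective and analytic in $x$; the map $\chi$ is $\phi_X^{-1}$ for the original pair and the identity for the replaced one. If $O$ has period $m$ and $P=f^m$, then near $O$
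\begin{equation}\label{varP}
\dot P=V\circ P-DP\cdot g_*V+\dots,
\end{equation}
where the omitted terms involve only the values of $V$ near the other points of the orbit.

Now let $O$ be regular for some $z_0$, and let $U$ be a small neighbourhood of $z_0$ in $[0,1]^d\times\Omega$. The point $O$ and the normal form (\ref{nf}) with $n=500$ depend holomorphically on $z$ in a complex ball around $U$. We may assume $\Psi_1>0$. Below $q$ is a large prime. All constants, and all terms $o(1)$ as $q\to\infty$, are uniform in $z\in U$.

Call an integer $p$ {\em admissible} for $z\in U$ if
$$1\le p-q\psi(z)/2\pi\le N+3.$$
Such $p$ is coprime to $q$. Put $\omega=2\pi p/q$, $\kappa=0.45\log q$, $\zeta=\rho e^{i\theta}$ and $I=\Psi(\rho^2)$. Then
\begin{equation}\label{tw}
P(\theta,I)=(\theta+I+r_1,\;I+r_2),\qquad g(\theta,I)=(-\theta,I).
\end{equation}
Let $|{\rm Im}\,\theta|\le\kappa+2$, $|I-\omega|\le2/q$, and let the complex parameter be within $q^{-2}$ of $z$. Then $|\rho|\asymp q^{-1/2}$, and both $|\zeta|$ and $|\zeta^*|$ lie between $cq^{-0.95}$ and $Cq^{-0.05}$. Hence $r=(r_1,r_2)=O(q^{-24})$. On the smaller domain $|{\rm Im}\,\theta|\le\kappa+1$, $|I-\omega|\le1/q$, the derivatives of $r$ of order at most two are $O(q^{-20})$. Let $e=(0,1)$.\\

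\noindent{\bf Lemma 1.} {\em For $|{\rm Im}\,\theta|\le\kappa$ there are a closed curve $\gamma(\theta)=(\theta,\omega)+O(q^{-18})$ and an odd $2\pi/q$-periodic function $s(\theta)=O(q^{-18})$ such that
$$P(\gamma(\theta)-s(\theta)e)=\gamma(\theta+\omega)+s(\theta)e,\qquad g\gamma(\theta)=\gamma(-\theta).$$
They are holomorphic in $\theta$ and in the parameter within $q^{-2}$ of $z$, and real for real data.}\\

{\em Proof.} We look for a number $s$ and points $x_j=(\theta+j\omega+\vartheta_j,\,\omega+y_j)$, with $q$-periodic sequences $\vartheta_j,y_j$ and $\sum_{j=1}^q\vartheta_j=0$, such that $P(x_j-se)=x_{j+1}+se$. This means
\begin{equation}\label{ls}
\begin{array}{l}
\vartheta_{j+1}-\vartheta_j-y_j+s=r_1(x_j-se),\\
y_{j+1}-y_j+2s=r_2(x_j-se).
\end{array}
\end{equation}
The linear operator on the left is inverted by two summations, and its inverse is $O(q^2)$ in the maximum norm. By the contraction principle there is a unique small solution. It is $O(q^{-18})$ and holomorphic.

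Put $\gamma(\theta)=x_0$. Uniqueness gives $x_j=\gamma(\theta+j\omega)$, and shows that $s$ has the periods $\omega$ and $2\pi$, hence the period $2\pi/q$. By reversibility, the points $gx_{-j}$ and the number $-s$ solve the problem for $-\theta$. This gives the symmetry. $\;\;\Box$\\

The Fourier coefficients of $s$ decay as $e^{-jq\kappa}$. Therefore, when $|{\rm Im}\,q\theta|$ is bounded,
\begin{equation}\label{A}
s(\theta)=A\sin q\theta+O(q^{-0.9q}),\qquad |A|\le q^{-0.45q}.
\end{equation}
Call the resonance $p/q$ {\em wide} if $|A|\ge q^{-0.75q}$. In this case put
$$\lambda=(2q^3|A|)^{1/2},\qquad L=\log(1/\lambda),$$
so that $q^{-0.375q}\le\lambda\le q^{-0.224q}$ and $L\ge q$. Let $F=P^q$ and $T=P^k$, where $0<k<q$ and $kp\equiv1\pmod q$.\\

\noindent{\bf Lemma 2.} {\em Let $p/q$ be wide for $z\in U$. Then there are real-analytic coordinates $\varphi\bmod 2\pi q$ and $u$ near $\gamma$, and an involution $\iota$, equal to $g$ or to $Tg$, such that for complex $(\varphi,u)$ with $|{\rm Im}\,\varphi|\le10$, $|u|\le10$,
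\begin{equation}\label{pend}
\begin{array}{l}
F(\varphi,u)=(\varphi,u)+\lambda\,(u,\sin\varphi)+o(\lambda),\\
P^j(\varphi,u)=(\varphi+2\pi jp,\,u)+o(1)\qquad(|j|\le q),\\
\iota(\varphi,u)=(-\varphi,u)+o(1).
\end{array}
\end{equation}
These relations hold, in the same coordinates, for all complex parameters within $\lambda^4$ of $z$.}\\

{\em Proof.} Write points as $\gamma(\theta)+ye$, so that $g(\theta,y)=(-\theta,y)$. The map $P$ takes $(\theta,-s(\theta))$ to $(\theta+\omega,s(\theta))$. With $v=y+s(\theta)$ it therefore has the form
$$\bar\theta=\theta+\omega+(1+O(q^{-17}))v,\qquad \bar v=2s(\bar\theta)+J(\theta)v+O(v^2).$$
Here $J(\theta)$ is the Jacobian of $P$ at $v=0$, and $J=1+O(q^{-17})$ for $|{\rm Im}\,\theta|\le\kappa-1$.

The function $\sum_{j=1}^q\log J(\theta+j\omega)$ is bounded in this strip and $2\pi/q$-periodic. It vanishes at $\theta=0$, because $\gamma(0)$ is fixed by both $g$ and $P^q$. So it is $O(e^{-q(\kappa-1)})=o(\lambda)$ for bounded $|{\rm Im}\,q\theta|$.

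Start with $y=O(\lambda/q^2)$ and note that $s=O(\lambda^2/q^3)$. By induction, for $0\le j\le q$ the iterates satisfy
$$v_j=y+o(\lambda/q^2),\qquad \theta_j=\theta+j\omega+jy+o(\lambda/q).$$
Hence $\prod_{j<q}J(\theta_j)=1+o(\lambda)$, and $s(\theta_j)=A\sin q\theta+o(|A|)$ by (\ref{A}). It follows that
$$y_q=y+2qA\sin q\theta+o(\lambda^2/q^2).$$
Put $u=q^2y/\lambda$. If $A>0$, take $\varphi=q\theta$ and $\iota=g$. If $A<0$, take $\varphi=q\theta-\pi$ and $\iota=Tg$. This gives (\ref{pend}); negative $j$ are covered by reversibility. A change of the parameter by $\lambda^4$ changes the maps in (\ref{pend}) by $O(q^C\lambda^3)=o(\lambda)$. $\;\;\Box$\\

By (\ref{pend}), $F$ has a unique fixed point near $(0,0)$. It is fixed by $\iota$, so its multipliers are $e^{\pm\mu}$, with $\mu=\lambda(1+o(1))$.\\

\noindent{\bf Lemma 3.} {\em Near this saddle there are coordinates $|x|,|y|\le r_0$, with $r_0$ independent of $q$, in which $\iota(x,y)=(y,x)$ and
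\begin{equation}\label{sad}
F(x,y)=\big(e^{\mu}x(1+O(xy)),\;e^{-\mu}y(1+O(xy))\big).
\end{equation}
The coordinate change and its inverse are uniformly bounded, holomorphic in the variables and the parameter, and real for real data.}\\

{\em Proof.} Linearise $\iota$ by the map $\frac12({\rm id}+D\iota\cdot\iota)$, with $D\iota$ taken at the saddle, and pass to an eigenbasis which $\iota$ permutes. Then $F=\Lambda+\lambda F_2$, where $\Lambda={\rm diag}(e^\mu,e^{-\mu})$, and $F_2$ is uniformly bounded and vanishes to second order at $0$.

The equation $\Gamma(e^\mu x)=F(\Gamma(x))$ for the unstable manifold $\Gamma(x)=(x,0)+\sum_{j\ge2}\Gamma_jx^j$ reads
$$\Gamma_j=\lambda(e^{j\mu}-\Lambda)^{-1}(F_2\circ\Gamma)_j .$$
As $|e^{j\mu}-e^{\pm\mu}|\ge\lambda/2$, it is solved by contraction in the norm $\|\cdot\|_r$, for a small fixed $r$. The map $(x,y)\mapsto\Gamma(x)+\iota\Gamma(y)$ commutes with $\iota$. It gives coordinates in which the axes are invariant and $F$ is linear on them. The first component of $F$ becomes $e^\mu x(1+b(x,y))$, with $b=O(\lambda)$ and $b(x,0)=0$.

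Since $b(0,y)=O(\lambda y)$, the product $c(y)=\prod_{j\ge0}(1+b(0,e^{-j\mu}y))$ is $1+O(y)$ uniformly. In the coordinates $(xc(y),yc(x))$ the new function $b$ vanishes on both axes, so it is $O(xy)$. The form of the second component follows from $F^{-1}=\iota F\iota$. $\;\;\Box$\\

Let $W^u$ be the upper unstable branch of the saddle; we orient the axes so that it corresponds to $x>0$. Then $W^s=T\iota W^u$ is the upper stable branch of the saddle near $(2\pi,0)$. As $q\to\infty$, the functional equation for $\Gamma$ turns into the equation of the unstable manifold of the pendulum $\dot\varphi=u$, $\dot u=\sin\varphi$. Also, by Gronwall's inequality, the iterates $F^j$ with $j=O(1/\lambda)$ approach the pendulum flow on complex neighbourhoods of fixed size. So both branches follow the separatrix $u=2\sin(\varphi/2)$. Near $\varphi=\pi$ they are graphs, $W^u=\{u=u^+(\varphi)\}$ and $W^s=\{u=u^-(\varphi)\}$, which depend holomorphically on the parameter.

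We shall know almost nothing about the shape of the splitting $u^+-u^-$. The next lemma is what makes this harmless.\\

\noindent{\bf Lemma 4.} {\em Let $\sigma\in C^2[3,4]$, with $\sigma(3)=\sigma(4)=0$, $0.9\le\max\sigma\le1$ and $|\sigma''|\le D$. Then there are $\tau_1,\tau_2\in(3,4)$ and $K\in[12,32]$ such that $\tau_2-\tau_1\ge1/(100D)$ and
$$\sigma(\tau_1)=\sigma(\tau_2)=\frac{2(\tau_1+\tau_2)}{K}\ge\frac12,\qquad
(2-K\sigma'(\tau_1))(2-K\sigma'(\tau_2))=2 .$$}

{\em Proof.} The conclusion passes to $C^2$-limits. So we may assume that $\sigma$ is a Morse function whose critical values are distinct and differ from $1/2$. Let $\tau_0$ be its point of global maximum. The set
$$\{(\tau_1,\tau_2):\ \tau_1\le\tau_0\le\tau_2,\ \ \sigma(\tau_1)=\sigma(\tau_2)\ge1/2\}$$
is a compact one-dimensional manifold. Its boundary consists of $(\tau_0,\tau_0)$ and of points where $\sigma=1/2$. Hence it contains an arc from $(\tau_0,\tau_0)$ to the level $1/2$.

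Along this arc define $K=2(\tau_1+\tau_2)/\sigma(\tau_1)\in[12,32]$. By the mean value theorem, $\sigma'(\tau_1)\ge0.4$ somewhere on the arc, and there $2-K\sigma'(\tau_1)<0$. So the product in the statement, which starts from $4$, vanishes somewhere and takes the value $2$ on the way.

At such a point $|\sigma'(\tau_i)|\le D(\tau_2-\tau_1)$, as $\sigma'(\tau_0)=0$. If $\tau_2-\tau_1$ were less than $1/(100D)$, the product would be at least $1.68^2>2$. $\;\;\Box$\\

\noindent{\bf Theorem 3.} {\em Let (\ref{pend}) hold for a real parameter value, and let $q$ be large. Then $P$ has a symmetric elliptic orbit of period $q$ in the annulus $|u|\le3$, and at least one of the following is true.\\
(i) $|u^+(\varphi)-u^-(\varphi)|\le\exp(-L^5/\lambda)$ for $|\varphi-\pi|\le c$, where $c>0$ is a constant.\\
(ii) The annulus $|u|\le3$ contains at least $q^{0.21q}$ non-symmetric periodic orbits of $P$ with non-real multipliers, whose periods are pairwise different and do not exceed $q^{0.8q}$.}\\

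{\em Proof.} The unique fixed point of $F$ near $(\pi,0)$ is fixed by the involution $T\iota$ and has multipliers $1\pm i\lambda+o(\lambda)$. This is the elliptic orbit.

{\em Step 1: the passage along the separatrix.} The fixed curve of $T\iota$ is close to the line $\varphi=\pi$, so it meets $W^u$ at a point $\xi_*$, which also lies on $W^s$. Choose $n_0=O(1/\lambda)$ such that $F^{-n_0}\xi_*=(x_0,0)$ with $r_0/4\le x_0\le r_0/3$. The map $G=T^{-1}F^{2n_0}$ takes $(x_0,0)$ to $(0,x_0)$, commutes with $F$, and satisfies $\iota G\iota=G^{-1}$.

Near these two points use coordinates $(t,E)$, where $E=xy$, and $x=x_0e^t$ near the first point, $y=x_0e^{-t}$ near the second. Both charts are positively oriented, and
\begin{equation}\label{Ft}
\iota(t,E)=(-t,E),\qquad F(t,E)=(t+\mu+O(E),\,E+O(E^2)).
\end{equation}
The map $G=(G_1,G_2)$ is holomorphic and uniformly bounded in a polydisc of fixed size. It preserves orientation, so $\det DG(0,0)=1$ by reversibility. Since $G$ commutes with $F$, the three functions
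$$\Delta(t)=G_2(t,0),\qquad G_1(t,0)-t,\qquad \det DG(t,0)-1$$
vanish at all points $t\in\mu\mathbb Z$ of a fixed disc. Dividing by the Blaschke factors of these zeros, we see that on a smaller disc all three are $O(\eta)$, where $\eta=e^{-c/\lambda}$. Hence $\partial_EG_2(t,0)=1+O(\eta)$, and in a fixed polydisc $|t|,|E|\le t_0$
\begin{equation}\label{G}
G(t,E)=\big(t+O(\eta+|E|),\;E+\Delta(t)+O(\eta|E|+|E|^2)\big).
\end{equation}

Let $\varepsilon=O(\eta)$ be the maximum of $|\Delta|$ on the real segment $[-t_0,t_0]$. The distance between $W^u$ and $W^s$ near $\xi_*$ is $O(\varepsilon)$, so (i) holds if $\varepsilon\le\exp(-2L^5/\lambda)$. From now on we assume that $\varepsilon>\exp(-2L^5/\lambda)$.

{\em Step 2: the normalised splitting.} The two-constants theorem in the upper and lower half-discs gives $|\Delta(t)|\le\varepsilon^{1-C|{\rm Im}\,t|}$ for $|t|\le t_0/2$. So the function
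$$S(\tau)=\Delta(\mu\tau)/\varepsilon$$
is uniformly bounded for $|\tau|\le1000$, $|{\rm Im}\,\tau|\le2L^{-5}$. In particular $S'=O(L^5)$ and $S''=O(L^{10})$ on $[-500,500]$.

The relation $GF=FG$ gives $\Delta(t+\mu)=\Delta(t)+O(\Delta(t)^2)$. Reversibility gives $G(-G_1(t,0),\Delta(t))=(-t,0)$, so (\ref{G}) yields $\Delta(t)+\Delta(-t+O(\eta))=O(\eta|\Delta(t)|)$. Therefore
\begin{equation}\label{S}
S(\tau+j)=S(\tau)+O(\lambda)\quad(j\in\mathbb Z),\qquad S(-\tau)=-S(\tau)+O(\lambda).
\end{equation}
The first relation holds whenever both arguments lie in $[-t_0/\mu,t_0/\mu]$. The second holds in $C^1[-100,100]$, by the Cauchy estimates.

The function $|S|$ attains the value $1$, and $S$ vanishes at the integers. By (\ref{S}), the function $\sigma=-S|_{[3,4]}$ satisfies the assumptions of Lemma 4 with $D=O(L^{10})$. Let $\tau_1,\tau_2,K$ be given by that lemma.

{\em Step 3: the return maps.} Put $E_n=x_0^2e^{-n\mu}$ and $K_n=\varepsilon/(\mu E_n)$. Since $K_{n+1}=e^\mu K_n$, there are at least $\lambda^{-0.98}\ge q^{0.21q}$ integers $n$ with
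$$|K_n-K|\le\lambda^{0.01}.$$
They satisfy $0<n\le3L^5/\lambda^2$ and $nE_n=O(\eta/\lambda^4)$. Fix one of them, and scale the coordinates by $t=\mu\tau$, $E=E_n(1+\mu w)$.

Take a point near $(0,x_0)$ with bounded complex $\tau$ and $w$. By (\ref{sad}) and induction, its first $n$ iterates stay in the chart of Lemma 3 and equal $(e^{j\mu}x,e^{-j\mu}y)$ up to factors $1+O(nE_n)$. So $F^n$ takes it to a point near $(x_0,0)$ with coordinates
$$\big(t+\log(1+\mu w)+O(nE_n),\;E(1+O(nE_n))\big).$$
Together with (\ref{G}), this shows that $\Pi_n=F^nG$ has the form
\begin{equation}\label{std}
\bar w=w+K_nS(\tau)+O(\lambda),\qquad \bar\tau=\tau+\bar w+O(\lambda)
\end{equation}
for $|\tau|,|w|\le200$, $|{\rm Im}\,\tau|\le L^{-5}$. On the real square $|\tau|,|w|\le100$, the remainders are $\lambda L^{O(1)}$ in $C^2$.

Put $\lambda_1=\lambda^{0.01}$. By (\ref{S}), (\ref{std}) and Lemma 4, $\Pi_n$ interchanges the points
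$$(\tau_2,\ \tau_1+\tau_2)\qquad\mbox{and}\qquad(-\tau_1,\ -\tau_1-\tau_2)$$
up to errors $O(\lambda_1)$. Up to errors $\lambda_1L^{O(1)}$, the matrix $D\Pi_n^2$ at the first point has determinant $1$ and trace
$$(2-K\sigma'(\tau_1))(2-K\sigma'(\tau_2))-2=0 .$$
Thus $({\rm id}-D\Pi_n^2)^{-1}$ at this point is $L^{O(1)}$, and so are the second derivatives of $\Pi_n^2$ nearby. By the Newton--Kantorovich theorem, $\Pi_n^2$ has a fixed point within $\lambda_1L^{O(1)}$ of this point. Its multipliers are $\pm i+o(1)$. Since $\Pi_n=P^{q(n+2n_0)-k}$, it is a periodic point of $P$ with non-real multipliers.

{\em Step 4: period and asymmetry.} We list the visits of this orbit to the rectangle ${\cal Q}=\{|\tau|\le10,\ |w|\le100\}$ near $(x_0,0)$. Iterate $F$, replacing the last step of $G$ by $T^{-1}F=P^{q-k}$. The resulting points go twice along the separatrix and past the saddle. They cross $\cal Q$ once in each round, in steps $\tau\mapsto\tau+1+O(\lambda)$. All other points of the $P$-orbit are their images under $P^j$, $0<j<q$. By (\ref{pend}), these lie along the other cells of the pendulum and miss $\cal Q$. So the orbit stays in $|u|\le3$, and meets $\cal Q$ only where
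$$\tau\in\{\tau_2,-\tau_1\}+\mathbb Z,\quad\mbox{up to errors }\lambda_1L^{O(1)} .$$

The numbers $\tau_1+\tau_2$, $2\tau_1$ and $\tau_2-\tau_1$ are at distance at least $cL^{-10}$ from $\mathbb Z$. For the first two, this follows from $S(\tau_i)\le-1/2$, $S(j-\tau_1)\ge1/2-o(1)$ and $S'=O(L^5)$. For the third, use Lemma 4 and $S(3)=0$.

The estimate for $\tau_1+\tau_2$ shows that the two rounds are different. Hence the minimal period is $2(q(n+2n_0)-k)\le q^{0.8q}$, and it determines $n$. A symmetric orbit would be invariant under $\iota G$. But by (\ref{Ft}) and (\ref{G}), this map takes the point of the orbit with $\tau\approx-\tau_1$ to a point of $\cal Q$ with $\tau\approx\tau_1$. By the other two estimates, that point is not on the orbit. $\;\;\Box$\\

We turn to probability. The first lemma bounds the chance that $N$ independent quantities are all abnormally small for some value of $a$.\\

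\noindent{\bf Lemma 5.} {\em Let $Z\subset[0,1]^d\times\Omega$, and let $\delta>0$ be small. Suppose that for each $z\in Z$ there is a holomorphic map $H$ from the complex ball of radius $\delta^{0.1}$ around $z$ to the closed unit polydisc in $\mathbb C^N$, real at real points, such that\\
(a) $|H_i|\le\delta^2$, $i=1,\dots,N$, at all points of $Z$ in this ball;\\
(b) the derivatives of $H$ at $z$ in some real directions $Y_1,\dots,Y_N$ with $\|Y_l\|_R\le1$ form a matrix with $|\det|\ge\delta^{N/2}$.\\
Then the projection of $Z$ to $\Omega$ has outer probability at most $\delta$.}\\

{\em Proof.} Use the components of $R^{|\alpha|}X_\alpha$ as coordinates on $\Omega$; each runs over $[-1,1]$. Divide the ranges of sufficiently many of them into intervals of length between $\delta$ and $2\delta$. This divides $\Omega$ into finitely many boxes of diameter $O(\delta)$ in $\|\cdot\|_2$. Divide $[0,1]^d$ into $O(\delta^{-2d})$ cubes of diameter at most $\delta^2$.

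Suppose the product of a cube and a box contains a point $z=(a,X)\in Z$, and take the corresponding $H$. If $(a',X')\in Z$ lies in the same product, then (a), Taylor's formula and the Cauchy estimates give
$$|D_XH(z)(X'-X)|\le C\delta^{1.8}.$$
Expand the determinant in (b) by multilinearity. Since $\|Y_l\|_R\le1$, the partial derivatives of $H$ with respect to some $N$ coordinates form a matrix with $|\det|\ge\delta^{N/2}$. Integrating first over these coordinates, we see that the displayed inequality holds on a fraction at most
$$C\delta^{1.8N}\delta^{-N/2}\delta^{-N}=C\delta^{0.3N}$$
of the box. Summation over boxes and cubes gives $C\delta^{0.3N-2d}\le\delta$. $\;\;\Box$\\

The second lemma is of Kupka--Smale type. Let $\cal M$ be the derivative of the period map at a point of a periodic orbit. We call the orbit {\em exceptional} in the following cases:
\begin{itemize}
\item it is non-symmetric, and either ${\cal M}\ne{\rm id}$ has eigenvalue $1$, or $\cal M$ has non-real eigenvalues and $\det{\cal M}=1$;
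\item it is symmetric, and either ${\cal M}\ne{\rm id}$ is unipotent, or the orbit is elliptic and not regular.
\end{itemize}

\noindent{\bf Lemma 6.} {\em For almost every $X$ and for every $a$, the map $f_z$ has at most $d$ exceptional orbits, if an orbit and its $g$-image are counted as one.}\\

{\em Proof.} Suppose there are $d+1$ of them for some $z$. By (\ref{var}), polynomials $Y$ realise arbitrary $3$-jets of $V$ at all points of these orbits and their $g$-images. So we can perturb each orbit separately, at one point $x$. We check that each orbit, with its type of degeneracy, is described by a system of equations which has one more equation than $x$ has coordinates, and whose derivative in $Y$ is surjective.

In the non-symmetric case $x$ varies in $M$. The equations are $P(x)=x$ and either $\det({\rm id}-{\cal M})=0$ or $\det{\cal M}=1$. Both functions of $\cal M$ have non-zero differentials at the matrices in question. Here $\dot P=V\circ P$ has an arbitrary $1$-jet, so the claim holds.

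In the symmetric case we may assume $gx=x$. Since $\det{\cal M}=1$ and ${\cal M}\ne\pm{\rm id}$, the involutions $g$ and $Pg$ are reflections near $x$. The point $x$ varies on the fixed curve of $g$, and the first equation says that it lies on the fixed curve of $Pg$. By (\ref{varP}), $V$ conjugates $Pg$, so it can move the latter curve transversely.

The second equation prescribes ${\rm tr}\,{\cal M}$ or, if there is no resonance of order at most $500$, says that $\Psi_1=0$. We vary it by fields $V$ with $V(x)=0$, which do not affect the first equation. In coordinates where $g={\rm diag}(1,-1)$, the matrix $\cal M$ is not diagonal. Hence a suitable linear off-diagonal $V$ changes the trace at the rate $2\,{\rm tr}(V{\cal M})\ne0$. The field $\rho^2\partial_\theta$ changes $\Psi_1$ at the rate $2$. This proves the claim.

Choose finitely many coefficients of $X$, say $j$ of them, with respect to which the derivative of the joint system is surjective. When the other coefficients are fixed, the nearby solutions $(x_0,\dots,x_d,a,X)$ form a manifold of dimension $j+d-(d+1)<j$. Its projection to the chosen coefficients has measure zero. It remains to apply Fubini's theorem, and to note that countably many neighbourhoods cover the solutions of all periods and types. $\;\;\Box$\\

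{\em Proof of Theorem 2.} Countably many neighbourhoods $U$ account for all regular orbits of all the maps $f_z$, so we fix one. Let $Z_q$ be the set of $z\in U$ for which the annulus
$${\cal A}_q=\{1\le q(I-\psi)\le10(N+3)\}$$
fails to contain both a symmetric elliptic orbit of $P$ and a collection of orbits as in Theorem 3(ii). We shall show that the outer probabilities of the projections of the sets $Z_q$ are summable.

{\em Narrow resonances.} Let $Z'_q$ be the set of $z\in U$ for which no admissible resonance is wide. We apply Lemma 5 with $\delta=q^{-0.15q}$. Given $z\in Z'_q$, take $N$ consecutive integers $p_i$ with $2\le p_i-q\psi(z)/2\pi\le N+2$. They remain admissible within distance $\delta^{0.1}$ of $z$. Let $A_i$ be the coefficient (\ref{A}) for $p_i/q$, and put $H_i=q^{0.45q}A_i$. Then $|H_i|\le1$, and (a) holds.

To verify (b), choose a complex-valued polynomial $Q$ and a real vector-valued polynomial $W$, with bounded degrees and coefficients, such that near $O$
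$$Q\circ\chi=\zeta+O(\rho^{10}),\qquad B\cdot W\circ\chi=\rho\partial_\rho+O(\rho^{10}),$$
and $Q\circ\chi$ vanishes to order $10$ at the other points of the orbit. Put
$$Y_l={\rm Im}(Q^q)\,(q|Q|^2)^{l-1}W,\qquad l=1,\dots,N.$$
Then $\|Y_l\|_R\le C^q$. The corresponding field $V$ vanishes to order at least $q>500$ along the orbit, so the normal form coordinates have zero variation. On ${\cal A}_q$, in the coordinates $(\theta,I)$,
$$V=c_l(\rho)\sin q\theta\;\partial_I+O(\rho^{q+7}),\qquad c_l(\rho)=2\rho^{q+2}\Psi'(\rho^2)(q\rho^2)^{l-1}.$$
The leading term changes sign under $g_*$, and the omitted terms of (\ref{varP}) are $O(\rho^{9q})$.

Let $\rho_i$ be the radius at which $I=2\pi p_i/q$. At the points $x_j-se$ for this resonance and real $\theta$, we get $\dot r_1=O(c_l(\rho_i))$ and $\dot r_2=2c_l(\rho_i)(\sin q\theta+o(1))$. Differentiate (\ref{ls}). The variations of all unknowns are $O(q^2c_l(\rho_i))$, and $Dr=O(q^{-20})$. So averaging the second equation over $j$ gives $\dot s=c_l(\rho_i)(\sin q\theta+o(1))$, whence
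$$\dot A_i=c_l(\rho_i)(1+o(1)).$$
The numbers $q\rho_i^2=(2\pi p_i-q\psi)/\Psi_1+o(1)$ are bounded and uniformly separated. By the Vandermonde formula, after the $Y_l$ are normalised, the determinant in (b) is at least $(C^{-q}q^{-0.05q})^N\ge\delta^{N/2}$ in modulus. Thus the projection of $Z'_q$ has outer probability at most $q^{-0.15q}$.

{\em Abnormally small splitting.} Let $Z_{q,n}$ be the set of $z\in Z_q$ which have a wide admissible resonance with $\lfloor1/\lambda\rfloor=n$. Here $n\ge q$. We apply Lemma 5 with $\delta=\exp(-n\log^4n)$.

Given $z\in Z_{q,n}$, fix the coordinates $(\varphi,u)$ of Lemma 2. Let $\varphi_*$ be the $\varphi$-coordinate of the point $\xi_*$ for this $z$, and put
$$\varphi_i=\varphi_*+\frac{\lambda i}{2N},\qquad H_i=u^+(\varphi_i)-u^-(\varphi_i),\qquad i=1,\dots,N.$$
Since $\delta^{0.1}<\lambda^4$, these functions are holomorphic and small in the required ball. At the points of $Z_q$ in this ball, case (ii) of Theorem 3 is excluded. So $|H_i|\le\exp(-L^5/\lambda)\le\delta^2$ there, which is (a).

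Let $\xi_i^+\in W^u$ and $\xi_i^-\in W^s$ be the points over $\varphi_i$, and let $\ell_i^\pm=du-(u^\pm)'d\varphi$ be the covectors at these points which annihilate the tangent lines. By (\ref{sad}), $\|\ell_i^\pm DF^{\pm j}\|\le Ce^{-j\mu}$ along the orbits of $\xi_i^\pm$. The points $F^{\mp j}\xi_i^\pm$, $j\ge0$, are uniformly bounded holomorphic functions of the parameter, so their variations are bounded in $j$. Differentiating the equations of these orbits, we obtain the Melnikov sum
$$\dot H_i=\sum_{j\ge0}\ell_i^+DF^j\dot F(F^{-j-1}\xi_i^+)+\sum_{j\ge0}\ell_i^-DF^{-j-1}\dot F(F^j\xi_i^-).$$
Substitute (\ref{var}) into the variation of $F=f^{mq}$. Then $\dot H_i$ becomes a linear combination of the values of $V$ at the points
\begin{equation}\label{list}
f^{-j}\xi_i^+,\quad gf^j\xi_i^-\quad(j\ge0),\qquad gf^{-j}\xi_i^+,\quad f^j\xi_i^-\quad(j\ge1).
\end{equation}
The term which corresponds to $\xi_i^+$ is $\ell_i^+V(\xi_i^+)$. The norms of all the coefficients add up to less than $\lambda^{-10}$, because $\|Df^j\|\le C^q$ for $j\le mq$, and the change to the coordinates $(\varphi,u)$ has derivative $O(\lambda^{-2})$.

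We claim that every entry of the lists (\ref{list}), $i=1,\dots,N$, other than the entry $\xi_l^+$, is at distance at least $c\lambda q^{-3/2}$ from $\xi_l^+$ in $M$. Indeed, the entries near $O$ are images under $P^{j'}$, $0\le j'<q$, of points $F^j\xi_i^\pm$ and $T\iota F^j\xi_i^\pm$ which lie along the separatrix. For $j'\ne0$ they belong to other cells of the pendulum. Along $W^u$ and $W^s$ the map $F$ increases $\varphi$. Near $\xi_*$ it does so by $(2+o(1))\lambda$, while $T\iota$ multiplies $\varphi-\varphi_*$ by $-1+o(1)$. So the entries within $O(\lambda)$ of $\xi_*$ satisfy
$$(\varphi-\varphi_*)/\lambda=\pm\frac{i}{2N}+2j+o(1),$$
and the value $l/2N$ occurs only for $\xi_l^+$ (note that $\xi_l^-$ is not an entry). As $\varphi$ has Lipschitz constant $O(q^{3/2})$, the claim follows.

Let $\beta=\lambda/q^2$ and $x^l=\chi(\xi_l^+)$. Choose a bounded vector $v_l\in\mathbb R^\nu$ with $B(\xi_l^+)v_l=\partial_u$, and put
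$$Y_l(x)=v_l\prod_{j=1}^\nu\left(\frac{\sin((x_j-x^l_j)/\beta)}{(x_j-x^l_j)/\beta}\right)^{\lceil L\rceil}.$$
Then $V(\xi_l^+)=\partial_u$, while $|V|\le(Cq^{-1/2})^L\le\lambda^{100}$ at all the other entries. So the matrix of the derivatives of the $H_i$ along the $Y_l$ is ${\rm id}+o(1)$. The norm $\|\cdot\|_R$ is submultiplicative and $q\le L$, so
$$\|Y_l\|_R\le\exp(CL/\beta)\le\exp(CL^3/\lambda)\le\delta^{-1/4}.$$
This gives (b). Thus the projection of $Z_{q,n}$ has outer probability at most $\exp(-n\log^4n)$.

{\em Conclusion.} We have $Z_q\subset Z'_q\cup\bigcup_{n\ge q}Z_{q,n}$. By the Borel--Cantelli lemma, almost every $X$ lies in the projections of only finitely many $Z_q$. Take such an $X$ for which Lemma 6 also holds, and any $a$ with $(a,X)\in U$.

For every large prime $q$, the annulus ${\cal A}_q$ contains a symmetric elliptic orbit and the orbits of Theorem 3(ii). At most $d$ of the latter are exceptional. Each of the others has non-real multipliers off the unit circle, so it forms a sink--source pair with its $g$-image. The annuli shrink to $O$, which proves the accumulation at $O$, and hence at all points of its orbit.

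Finally, given a large $n$, take the largest prime $q$ with $mq^{0.8q}\le n$. The ratio of consecutive primes tends to $1$, so $\log n=(0.8+o(1))q\log q$. The number of sinks just found is at least $q^{0.21q}-d\ge n^{1/4}$. $\;\;\Box$\\

Theorem 1 is the case $d=0$, since then, by Lemma 6, all symmetric elliptic orbits are almost surely regular.

We now pass to invariant curves. Let $C$ be a closed curve of minimal period $m$ for $f$, which is invariant under $g$ or $h$. We call $C$ a {\em KAM-curve} if there are smooth coordinates $(\theta,I)$ near it in which $C=\{I=\psi\}$ with $\psi/2\pi$ Diophantine, the involution is $(\theta,I)\mapsto(-\theta,I)$, and
$$f^m(\theta,I)=(\theta+I,\,I)+O((I-\psi)^3).$$
This is the form to which averaging brings a reversible map near a smooth symmetric Diophantine curve with non-zero twist \cite{Sevr,GLRT}.\\

\noindent{\bf Theorem 4.} {\em Let $f_a$, $a\in[0,1]^d$, be any real-analytic family of reversible maps. For almost every $X\in\Omega$ and for every $a$, all points of all KAM-curves of $(f_a)_X$, and all its non-degenerate symmetric elliptic points, are limits of sinks and of sources.}\\

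{\em Proof.} Let $X$ satisfy Theorem 2 and Lemma 6. Denote the period map by $P$ and the local involution by $g$. In the case of an elliptic point, use (\ref{nf}) with $n=4$ and $\Psi_1>0$, and put $I=\psi+\Psi_1\rho^2$. For a large prime $q$ take $p$ with $1\le p-q\psi/2\pi<2$, and let $J=qI-2\pi p$.

In both cases, on the annulus $|J|\le1$, the map $P$ differs from $(\theta,J)\mapsto(\theta+(2\pi p+J)/q,\,J)$ by $O(q^{-3/2})$ in $C^1$. So $F=P^q=(F_1,F_2)$ tends to $(\theta+J,J)$ in $C^1$. Each fixed point of $F$ has period $q$ for $P$. As $q\to\infty$, its $P$-orbit tends to the elliptic point, or to the whole curve.

The equation $F_1(\theta,J)=\theta$ defines a closed curve $J=J(\theta)$. The fixed points of $F$ are the zeros of $b(\theta)=F_2(\theta,J(\theta))-J(\theta)$, and at such a point
$$\det({\rm id}-DF)=-b'(\theta)\,\partial_JF_1 .$$
There is at least one zero. Indeed, $x=(0,J(0))$ and $F(x)$ are both fixed by $g$, so $F^2(x)=x$; hence $F(x)$ also lies on the curve, and $F(x)=x$.

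For large $q$ none of these orbits is exceptional, so all zeros of $b$ are simple. The signs of $b'$ at the zeros alternate, so there is a fixed point with $\det({\rm id}-DF)>0$. Its multipliers are close to $1$, so they are either non-real, or real and on the same side of $1$. If its orbit is non-symmetric, then, being non-exceptional, it forms a sink--source pair with its $g$-image. If the orbit is symmetric, then it is elliptic and regular, and Theorem 2 gives sinks and sources near each of its points. $\;\;\Box$\\

This has a consequence for smooth maps. (For generic area-preserving families, Asaoka \cite{As} used KAM-curves to obtain fast growth of the number of periodic points.)\\

\noindent{\bf Theorem 5.} {\em Let $M$ be compact and $3\le r\le\infty$. For a $C^r$-generic family $f_a$, $a\in[0,1]^d$, of reversible maps and for every $a$, each non-degenerate symmetric elliptic point of $f_a$ is a limit of sinks and of sources. Each regular one is also a limit of other symmetric elliptic points.}\\

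{\em Proof.} Fix an analytic metric on $M$, and normalise $\Psi_1$ by requiring that $d\zeta$ preserve area at $O$. Given a family and $j\ge1$, consider the pairs $(a,O)$ such that $O$ is a symmetric elliptic point of period at most $j$, with $|\Psi_1|\ge1/j$ and $|e^{il\psi}-1|\ge1/j$ for $1\le l\le4$. They form a compact set which depends upper semicontinuously on the family. So the following condition is open: for all these pairs, $f_a$ has a sink and a source at distance less than $1/j$ from $O$. The same is true with $500$ in place of $4$, and with another symmetric elliptic point in place of the sink and the source.

By Theorems 2 and 4, with $\epsilon$ a small constant, every analytic reversible family is a limit of families which satisfy all these conditions. It remains to check that analytic reversible families are dense.

Let $h_a=f_a\circ g$. Take linear maps $E_0(x,y):T_xM\to T_yM$, analytic in $(a,x,y)$ and close to $Dh_a(x)$ when $y=h_a(x)$. Near the graph of $h_a$, the maps
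$$E(x,y)=E_0(x,y)\big(E_0(y,x)E_0(x,y)\big)^{-1/2}$$
satisfy $E(y,x)E(x,y)={\rm id}$. Let $k_a$ be an analytic family of maps which is $C^r$-close to $h_a$. The equation
$$\exp_y^{-1}k_a(x)=E(x,y)\exp_x^{-1}k_a(y)$$
is invariant under the exchange of $x$ and $y$. For $k_a=h_a$ it has the solution $y=h_a(x)$, at which the $y$-derivative of the difference of the two sides is close to $-2\,{\rm id}$. By the implicit function theorem, it has a unique solution $y=\tilde h_a(x)$ near $h_a$, which is analytic and $C^r$-close to $h_a$. By uniqueness $\tilde h_a$ is an involution, and $\tilde h_a\circ g$ is the required family. $\;\;\Box$\\

We end with what is not proved here. For $r\le\infty$, Theorem 5 concerns generic families; we do not prove prevalence in these classes. We also do not prove that KAM-curves are accumulated by elliptic points. Finally, apart from the non-vanishing conditions of Lemma 6, randomness was used only to exclude abnormally narrow resonances and abnormally small splitting. We expect that it is not needed for this.\\

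\noindent{\bf Conjecture.} {\em Let $f$ be an analytic or $C^\infty$ reversible map whose non-symmetric periodic orbits are hyperbolic and whose symmetric periodic orbits have no multiplier $1$. Then each non-degenerate symmetric elliptic point of $f$ is a limit of sinks and of sources.}

\end{document}
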